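\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Flow-Time Scheduling on Many Resources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online weighted flow time when jobs share $d$ divisible resources, a model that contains polytope scheduling with $d$ packing constraints. We show that speed $\Theta(\sqrt{\log d})$ is necessary and sufficient for a constant competitive ratio. The lower bound holds for randomized clairvoyant algorithms, so no constant speed suffices for general polytopes. For packing constraints, speed $O(\sqrt{\log d})$ also gives an $O(\log d)$-competitive \emph{non-clairvoyant} algorithm. The upper bounds come from a dual-fitting argument in which each job divides its weight among the resources.
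\end{abstract}

\section{Introduction}

Weighted flow time is a standard measure of the service that an online scheduler provides. Constant competitive ratios are impossible even on one machine~\cite{BC09,Lin26}, so one usually lets the algorithm run faster than the optimum~\cite{KP00}. Slightly more speed is then enough on one machine, and even on unrelated machines~\cite{AGK12,IKMP14}. In those models a job uses one machine at a time.

In this paper a job may need several resources \emph{at once}: processors together with memory, or all the links on a path. There are $d$ resources, and the rate of a job is a concave function of the bundle it holds. The central case is that of \emph{fixed demands}, where the rates $x_j$ must satisfy $\sum_j b_{ij}x_j\le 1$ for each resource $i$. This is the \emph{polytope scheduling problem} of Im, Kulkarni and Munagala~\cite{IKM18}. For $n$ jobs, they showed that Proportional Fairness is $O(\log n)$-speed $O(\log n)$-competitive. They also showed that deterministic algorithms that do not know the job sizes need speed $\Omega(\sqrt{\log n})$.

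Constant speed is known to suffice for several classes of polytopes~\cite{IKM18,CIP25,JLZ26}. To our knowledge, it was open whether it suffices for all polytopes when sizes are known on arrival (the \emph{clairvoyant} setting). Nor was any speed bound known that is sublinear in $d$ and independent of $n$. In \S\ref{sec:hard} we rule out constant speed.

\begin{theorem}[Lower Bound]\label{thm:lb}
For all sufficiently large $d$, every randomized clairvoyant algorithm with speed at most $2^{-10}\sqrt{\log_2 d}$ has competitive ratio at least $2^{d^{1/4}}$, even for fixed demands and unit weights.
\end{theorem}

The difficulty is that a job may have one short opportunity to run cheaply alongside other jobs. The algorithm learns which job should have used the opportunity only after it has passed. With $d$ resources this can happen on $\Theta(\log d)$ time scales simultaneously. Our main result matches the lower bound.

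\begin{theorem}[Upper Bound]\label{thm:ub}
There is a deterministic clairvoyant algorithm with speed $O(\sqrt{\log d})$ that is $4$-competitive for weighted flow time, for arbitrary concave rate functions.
\end{theorem}

Hiding the sizes does not move this threshold, provided we accept a logarithmic ratio.

\begin{theorem}[Unknown Sizes]\label{thm:nc}
For fixed demands, with or without caps on the rates of individual jobs, there is a deterministic non-clairvoyant algorithm that is $O(\sqrt{\log d})$-speed $O(\log d)$-competitive.
\end{theorem}

Along the way we show that Proportional Fairness alone is $O(\log d)$-speed $O(1)$-competitive (Theorem~\ref{thm:pf}). None of these guarantees depends on the number of jobs, their sizes or their weights.

Our algorithms add up two rate vectors. The first is proportionally fair. The second is greedy: it maximizes the value processed per unit time. In the clairvoyant algorithm, each job is \emph{quoted} a flow time when it arrives, and its value is its weight times its quote. The fair rule meets most quotes up to a constant factor. The greedy rule ensures that the jobs that finish later than in the optimum carry only a small part of the total value.

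The analysis builds on an idea of Gupta, Kumar and Singla~\cite{GKS21} for bags of tasks on related machines. They analyze a fair rate assignment by dual fitting, using variables $\delta$ that divide the weight of a job among its tasks in a way that does not change with time. A suitable choice of this division replaces a loss in the number of tasks by a loss in the number of machine speeds. We divide the weight of a job among the \emph{resources} instead, and this replaces $n$ by $d$. Two further steps are needed. \textbf{(i)}~We compute the division online, in proportion to the prices created by earlier jobs. Prices then grow exponentially with load, which shows that the quotes can be met. \textbf{(ii)}~We let prices grow about $\sqrt{\log d}$ times faster than ordinary dual fitting can afford, and use the greedy rule to recover this factor.

\subsection{Related Work}
The closest work is~\cite{IKM18}. Besides the bounds above, it shows that speed $e+\varepsilon$ suffices when removing a job never lowers the fair rate of another. Chen, Im and Petety~\cite{CIP25} obtain speed $1+\varepsilon$ for clairvoyant algorithms under substitutes conditions. J\"ager, Lindermayr and Zondervan~\cite{JLZ26} show that Proportional Fairness needs only speed $2+\varepsilon$ on support-submodular polytopes, and speed $2c+\varepsilon$ on binary constraint matrices with at most $c$ ones per column. For general fixed demands, speed $O(d)$ follows by merging the resources into one machine. Our speed bound improves on the $O(\log n)$ of~\cite{IKM18} whenever $\log d=o(\log^2 n)$.

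Weighted \emph{completion} time is easier: Proportional Fairness is $4$-competitive on every polytope without extra speed~\cite{JLZ26}. The LP of~\cite{GKS21} has been used for completion times of groups of jobs on polytopes~\cite{LLM25}. The dependence on $d$ of another fairness rule is determined in~\cite{BIL26}, also for completion times.

We use several classical tools. Proportional Fairness was developed for networks in~\cite{KMT98}, and the greedy rule is the max-weight rule of~\cite{TE92}. Exponential prices come from online routing~\cite{AAP93}, and dual fitting for flow time from~\cite{AGK12}. Running a job at its average rate over a window follows~\cite{YDS95}. Charging a job only for earlier arrivals follows~\cite{IKMP14}, and neglecting the oldest jobs follows~\cite{EP12}. The shrinking sets of resources in our lower bound resemble those of~\cite{ANR95}.

\subsection{Paper Organization}
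The model and the lower bound are in \S\ref{sec:hard}. We describe the algorithm in \S\ref{sec:alg} and the dual program in \S\ref{sec:lp}. The guarantee for speed $O(\log d)$ is in \S\ref{sec:one}. Theorem~\ref{thm:ub} is proved in \S\ref{sec:two} and Theorem~\ref{thm:nc} in \S\ref{sec:three}.

\section{Problem Statement and the $\Omega(\sqrt{\log d})$ Hardness}\label{sec:hard}

There are $d\ge2$ resources, each with one unit of supply. Job $j$ has a release date $r_j$, a weight $w_j>0$, a size $p_j>0$, and a \emph{rate function} $u_j:[0,1]^d\to\mathbb{R}_{\ge0}$. This function is continuous, concave and non-decreasing, with $u_j(0)=0<u_j(\one)$. In particular $u_j(cy)\ge c\,u_j(y)$ for $c\in[0,1]$. A job has \emph{fixed demands} if
\[ u_j(y)=\min\Big\{c_j,\ \min_{i:\,b_{ij}>0} y_i/b_{ij}\Big\} \]
for a non-zero vector $b_j\in\mathbb{R}^d_{\ge0}$ and a cap $c_j\in(0,\infty]$.

At each time, a schedule gives the jobs \emph{bundles} $y_j\ge0$ with $\sum_j y_j\le\one$. At speed $s$ it may process job $j$ at any rate up to $s\,u_j(y_j)$. If $j$ completes at time $C_j$, its flow time is $F_j=C_j-r_j$, and the objective is $\sum_j w_jF_j$. The algorithm learns $w_j$ and $u_j$ at time $r_j$. A clairvoyant algorithm also learns $p_j$ then. We place no restriction on computation.

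The finitely many jobs are numbered in order of arrival. Let $A^t=\{j:r_j\le t<C_j\}$ be the set of jobs \emph{alive} in the algorithm's schedule, and let $a_j(t)=t-r_j$ be the \emph{age} of $j$. The algorithm's cost is $\ALG=\int w(A^t)\,dt$. We compare it with a fixed, arbitrary unit-speed schedule, called the optimum. It has rates $x^*_j(t)$, flow times $F^*_j$ and cost $\OPT$.

Theorem~\ref{thm:lb} follows from the next proposition.

\begin{proposition}\label{prop:lb}
Let $M\ge2$ be an integer, let $R\ge2$ be even, and put $D=M^2$. Suppose $d\ge1024\,D\,4^D\ln(RM)$. Then every randomized clairvoyant algorithm with speed $s\le M/256$ has competitive ratio at least $R/(16M)$. The instances have at most $M(RM)^D$ jobs, unit weights, fixed demands and no caps.
\end{proposition}

Indeed, take $M=\lfloor\frac12\sqrt{\log_2d}\rfloor$ and $R=2^{\lceil d^{1/3}\rceil}$. Then $4^D\le\sqrt d$, so the hypothesis holds for large $d$, and Theorem~\ref{thm:lb} follows. We may also fix $s\ge1$, take $M=\lceil256s\rceil$, and let $R$ grow. This gives a ratio of $n^{\Omega(1/s^2)}$ on instances with at most $n$ jobs and only $O_s(\log n)$ resources.

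\paragraph{Rounds and labels.}
Call $[0,T)$ the \emph{phase} of level $0$. For $\ell=1,\dots,D$, cut each phase of level $\ell-1$ into $R$ equal \emph{rounds} of level $\ell$; that phase is their \emph{parent}. Then cut each round into $M$ equal phases of level $\ell$, and call the first one its \emph{opening}. There are at most $(RM)^D$ rounds in all. We write $|Q|$ for the length of round $Q$.

For each round $Q$, every resource gets a label, which is either the word \emph{light} or a vector in $\{0,1\}^M$. A resource \emph{passes} $(Q,0)$ if its label for $Q$ is light. For $m\in[M]$, it \emph{passes} $(Q,m)$ if that label is a vector with $m$-th bit $0$, and it is \emph{hit by} $(Q,m)$ if the label is a vector with $m$-th bit $1$. We fix labels with the following property, and the algorithm may know them. (The proof is in Appendix~\ref{sec:app}.)

\begin{lemma}\label{lem:labels}
There are labels for which the following holds. Let $Q_1\supset\dots\supset Q_D$ be rounds of levels $1,\dots,D$, and let $m_1,\dots,m_D\in\{0,\dots,M\}$. Let $I$ be the set of resources that pass every $(Q_\ell,m_\ell)$. Then $I\ne\emptyset$. Moreover, for every round $Q$ and $h\in[M]$, at least $|I|/8$ resources of $I$ are hit by $(Q,h)$, unless $Q=Q_\ell$ and $m_\ell\in\{0,h\}$ for some $\ell$.
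\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:lb}]
We give each resource a supply of $4$; dividing all demands by $4$ restores unit supplies. By Yao's principle, it suffices to consider a deterministic algorithm on a random instance.

\emph{The instance.} Each round $Q$ draws an independent uniform \emph{secret} $h_Q\in[M]$. Its opening has type $0$, and its other phases have the types in $[M]\setminus\{h_Q\}$, in increasing order. In the phase of level $0$, all resources are \emph{active}. In the phase of type $m$ of round $Q$, a resource is active if it is active in the parent of $Q$ and passes $(Q,m)$. Thus at each time $t<T$ the current phases have nested active sets $I_0(t)\supseteq\dots\supseteq I_D(t)\neq\emptyset$.

A round of level $\ell$ is \emph{used} if at most $2M$ of the phases of levels $1,\dots,\ell-1$ that contain it are openings. This does not depend on the secrets. At its start, a used round $Q$ releases jobs $(Q,1),\dots,(Q,M)$, each of size $|Q|/M$. Job $(Q,m)$ has demand $0$ for resources that are not active in the parent of $Q$. For an active resource, its demand is $1/M$ if the label for $Q$ is light, and is the $m$-th bit of the label otherwise. The demand vector is non-zero because the opening of $Q$ has an active resource.

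\emph{The optimum.} In each used round, run $(Q,h_Q)$ during the opening and $(Q,m)$ during the phase of type $m$, at rate $1$. Consider the job running at level $\ell$ at time $t$. It uses nothing outside $I_{\ell-1}(t)$, and at most one unit of each resource in $I_{\ell-1}(t)\setminus I_\ell(t)$. On $I_\ell(t)$ it uses $1/M$ during an opening and nothing otherwise. At most $2M+1$ used rounds are in their openings at once. So each resource has load at most $1+(2M+1)/M\le4$, and the schedule is feasible. At most $M$ jobs per level are alive at any time, hence $\OPT\le M^3T$.

\emph{The algorithm.} Let $x_j(t)$ be its rates, and let $\phi_j(t)$ be the average demand of job $j$ over the resources in $I_D(t)$. Averaging the supply constraints gives $\sum_j\phi_j(t)x_j(t)\le4s$. For a used round $Q$, put $\cost(Q)=\sum_{j\text{ of }Q}\int_0^T\phi_j(t)x_j(t)\,dt$. Then $\sum_Q\cost(Q)\le4sT$.

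Let $X_Q$ be the processing that the jobs of $Q$ receive during its opening, and let $Y_Q$ be the part that goes to $(Q,h_Q)$. Call $Q$ \emph{late} if $(Q,h_Q)$ is unfinished when the parent of $Q$ ends. During the opening, every job of $Q$ has $\phi_j(t)=1/M$. From the end of the opening to the end of the parent, job $(Q,h_Q)$ has $\phi_j(t)\ge1/8$. This follows from Lemma~\ref{lem:labels}, because no phase of $Q$ has type $h_Q$. Therefore
\[ \cost(Q)\ \ge\ \frac{X_Q}{M}+\frac18\Big(\frac{|Q|}{M}\cdot\one[Q\text{ is not late}]-Y_Q\Big). \]
The jobs released before the opening of $Q$ ends are independent of $h_Q$. Hence $\E[Y_Q]=\E[X_Q]/M$, and
\begin{equation}\label{eq:round}
\E[\cost(Q)]\ \ge\ \frac{|Q|}{8M}\cdot\Pr[Q\text{ is not late}].
\end{equation}

Call a used round \emph{early} if it is among the first $R/2$ rounds of its parent. A uniformly random time lies in $D/M=M$ openings in expectation. By Markov's inequality, the used rounds of each level have total length at least $T/2$. So the early rounds of all levels have total length at least $M^2T/4$. If an early round $Q$ is late, then $(Q,h_Q)$ has flow time at least $R|Q|/2$. Such rounds therefore have total length at most $2\ALG/R$. Summing~\eqref{eq:round} over the early rounds gives
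\[ 4sT\ \ge\ \frac1{8M}\Big(\frac{M^2T}{4}-\frac{2\,\E[\ALG]}{R}\Big). \]
For $s\le M/256$ this yields $\E[\ALG]\ge RM^2T/16$, whereas $\OPT\le M^3T$ always.
\end{proof}

\section{The Scheduling Algorithm}\label{sec:alg}

Let $\cP^t$ be the set of rate vectors that can be given to the jobs of $A^t$ at unit speed. It is compact, convex and downward closed, and it contains a strictly positive vector. Each alive job will have a \emph{value} $\theta_j(t)\ge0$ per unit of processing, which changes only finitely often. At time $t$ we compute two vectors.
\begin{itemize}
\item The \emph{fair} vector $f(t)$ maximizes $\sum_{j\in A^t}w_j\log x_j$ over $x\in\cP^t$.
\item The \emph{greedy} vector $g(t)$ maximizes $\sum_{j\in A^t}\theta_j(t)\,x_j$ over $x\in\cP^t$.
\end{itemize}
The algorithm uses the rates $s_1f(t)+s_2g(t)$, and recomputes them when the alive set or a value changes. By convexity, these rates are feasible at speed $s_1+s_2$. Fair rates are positive, so $\ALG$ is finite. The case $s_2=0$ is Proportional Fairness.

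\subsection{Properties of the Rate Assignment}

The first lemma says that the fair rule performs almost as well as any rates we can exhibit. In each application we will designate some alive jobs of positive age as \emph{ripe} at time $t$. A job is \emph{settled} if it is ripe at every age in $[F_j/2,F_j)$.

\begin{lemma}[Fair Rule]\label{lem:fair}
Let $H>0$ and $s_1\ge128H$. Suppose that for every $t$ there is a vector $x\in\cP^t$ with $x_j\ge p_j/(H\,a_j(t))$ for all ripe jobs $j$, except for a set of weight at most $w(A^t)/32$. Then the settled jobs contribute at most $\ALG/4$ to the objective.
\end{lemma}
\begin{proof}
The first-order optimality condition for $f(t)$ states that $\sum_{j\in A^t}w_jx_j/f_j(t)\le w(A^t)$ for all $x\in\cP^t$. Call $j$ \emph{slow} at time $t$ if $s_1f_j(t)<4p_j/a_j(t)$. A slow job with $x_j\ge p_j/(Ha_j(t))$ has $x_j/f_j(t)>32$, so such jobs have total weight at most $w(A^t)/32$. Hence the jobs that are both ripe and slow have weight at most $w(A^t)/16$.

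An alive job that is not slow runs at rate at least $4p_j/F_j$, which can last for at most $F_j/4$ time. So a settled job is ripe and slow for at least $F_j/4$ time. Integrating over time gives $\sum_{j\text{ settled}}w_jF_j/4\le\ALG/16$.
\end{proof}

Let $V_j(t)=\int_{r_j}^t\theta_j(t')\,s_2g_j(t')\,dt'$ be the value that the greedy rule has \emph{collected} from $j$ by time $t$. Write $V_j=V_j(C_j)$ and $V=\sum_jV_j$.

\begin{lemma}[Greedy Rule]\label{lem:greedy}
If $s_2>0$, then $\displaystyle\sum_{j:\,F_j\ge F^*_j}\int\theta_j(t)\,x^*_j(t)\,dt\le V/s_2$.
\end{lemma}
\begin{proof}
A job with $F_j\ge F_j^*$ is in $A^t$ whenever the optimum processes it. So $x^*(t)$, restricted to these jobs, lies in $\cP^t$, and its value is at most that of $g(t)$. Now integrate over $t$.
\end{proof}

\subsection{Defining the Quotes}\label{sec:quotes}

Fix a parameter $\eta>0$ and put $K=\max\{1,8\eta\}$. On arrival, job $j$ receives a \emph{quote} $\tau_j$, a bundle $y_j$, and a \emph{split} $\delta_j\in\mathbb{R}^d_{\ge0}$ of its weight. These never change afterwards. For $\tau\in\{2^m:m\in\mathbb{Z}\}$, the prices that $j$ faces are
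\[ \lambda^j(\tau)\ =\sum_{k<j:\ C_k>r_j,\ \tau_k\ge\tau}\delta_k . \]
Job $j$ \emph{accepts} $\tau$ if some bundle $y\in[0,1/K]^d$ satisfies
\[ u_j(y)\ge p_j/\tau\qquad\text{and}\qquad\ip{\lambda^j(\tau)}{y}\le w_j . \]
Every sufficiently large $\tau$ is accepted, since then $\lambda^j(\tau)=0$. No $\tau<p_j/u_j(\one)$ is accepted. Let $\tau_j$ be the smallest accepted power of two, let $y_j$ be a bundle that witnesses it, and set
\begin{equation}\label{eq:split}
\delta_{ij}\ =\ \eta\,\big(\lambda^j_i(\tau_j)\,y_{ij}+w_j/d\big)\qquad\text{for each resource }i.
\end{equation}
Since $y_j$ costs at most $w_j$, we have
\begin{equation}\label{eq:norm}
\delta_{ij}\ge\eta w_j/d\quad\text{for all }i,\qquad\text{and}\qquad\|\delta_j\|_1\le2\eta w_j .
\end{equation}
The clairvoyant algorithm uses the constant values $\theta_j=w_j\tau_j/p_j$.

\section{The Analysis and Intuition}\label{sec:lp}

A \emph{plan} for job $j$ is a pair $(F,y)$. Here $y(t)\in[0,1]^d$ vanishes outside $[r_j,r_j+F]$ and satisfies $\int u_j(y(t))\,dt\ge p_j$. Consider the linear program that picks a distribution over plans for each job, uses at most one unit of each resource in expectation at each time, and pays $\kappa w_jF$ for a plan of job $j$. Its dual has a variable $\alpha_j$ for each job and a vector $\beta_t\in\mathbb{R}^d_{\ge0}$ for each time. The dual constraints are
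\begin{equation}\label{eq:dual}
\alpha_j\ \le\ \kappa\,w_jF+\int\ip{\beta_t}{y(t)}\,dt\qquad\text{for every job $j$ and every plan $(F,y)$ for $j$.}
\end{equation}
Apply~\eqref{eq:dual} to the plans that the optimum follows, and sum over jobs. Its bundles add up to at most $\one$ at each time, so every feasible dual solution satisfies
\begin{equation}\label{eq:weak}
\sum_j\alpha_j-\int\|\beta_t\|_1\,dt\ \le\ \kappa\cdot\OPT .
\end{equation}

\subsection{Interpreting the Duals}

We will take $\alpha_j$ to be about $w_j\tau_j$, and $\beta_t$ to be the sum of the splits of the jobs that are alive or finished recently. Because splits do not change with time, later arrivals can only raise $\beta_t$. A job that was quoted a long time because of high prices will therefore still face those prices in any plan that finishes much sooner. By~\eqref{eq:norm}, the total price is about $\eta$ times the alive weight. So~\eqref{eq:weak} bounds $\sum_jw_j\tau_j$ by roughly $K\cdot\OPT+\eta\cdot\ALG$.

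A small $\eta$ is good for this bound, but a large $\eta$ makes the quotes easier to meet. By~\eqref{eq:split}, the price of a resource doubles whenever its load grows by $O(1/\eta)$, and only prices within a factor $O(d)$ of each other matter. So the fair rule needs speed about $(\log d)/\eta$. If $\eta$ is a small constant, we can absorb the term $\eta\cdot\ALG$ directly. If $\eta$ is large, we absorb it using Lemma~\ref{lem:greedy} with $s_2\approx\eta$. The total speed is then about $\eta+(\log d)/\eta$, which is smallest at $\eta\approx\sqrt{\log d}$.

\subsection{From Splits to Loads}

From now on, let $L=\log_2(128d)$. The next lemma makes the doubling argument precise. It allows a job to ignore its nearest predecessors, which we will need in \S\ref{sec:three}.

\begin{lemma}[Bounded Load]\label{lem:load}
Let $S$ be a set of jobs. Suppose each $j\in S$ has a vector $y_j\in[0,1/\eta]^d$ and a vector $\delta_j$ satisfying~\eqref{eq:norm}. Suppose also that for all $j\in S$ and all resources $i$,
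\begin{equation}\label{eq:growth}
\delta_{ij}\ \ge\ \eta\,y_{ij}\sum_k\delta_{ik},
\end{equation}
where the sum is over those $k\in S$ with $k<j$ and $\sum_{l\in S:\,k\le l\le j}y_{il}>1/\eta$. Then there is a set $S'\subseteq S$ with $w(S\setminus S')\le w(S)/32$ and $\sum_{j\in S'}y_j\le(4L/\eta)\cdot\one$.
\end{lemma}
\begin{proof}
Assume $S\neq\emptyset$. Let $h$ be the first job of $S$ such that the jobs of $S$ up to and including $h$ have weight more than $w(S)/32$. Put $S'=\{j\in S:j\ge h\}$.

Fix a resource $i$, and call $y_{ij}$ the load of $j$. Scan the jobs of $S$ after $h$ in order, closing a \emph{block} whenever its load exceeds $1/\eta$. This produces $N$ blocks, each with load in $(1/\eta,2/\eta]$, and a remainder with load at most $1/\eta$. Let $Z_m$ be the sum of $\delta_{ik}$ over the jobs of $S$ up to the end of block $m$, and let $Z_0$ be the sum up to $h$. By~\eqref{eq:norm}, $Z_0\ge\eta\,w(S)/(32d)$ and $Z_N\le2\eta\,w(S)$.

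Let $j$ lie in block $m+2$. All of block $m+1$ lies between $j$ and any job counted in $Z_m$, so~\eqref{eq:growth} gives $\delta_{ij}\ge\eta\,y_{ij}Z_m$. Summing over block $m+2$ shows that $Z_{m+2}\ge2Z_m$. Hence $2^{\lfloor N/2\rfloor}\le64d$, and so $N\le2L-1$. Counting $h$, the blocks and the remainder, the load of $S'$ is at most $(2N+2)/\eta\le4L/\eta$.
\end{proof}

\section{Analysis I: A Weaker Guarantee with Speed $O(\log d)$}\label{sec:one}

We begin with Proportional Fairness on its own. Here the quotes appear only in the analysis, so the algorithm is non-clairvoyant.

\begin{theorem}\label{thm:pf}
For arbitrary concave rate functions, Proportional Fairness with speed $2^{16}L$ is $16$-competitive.
\end{theorem}

The two lemmas behind this theorem hold for every $s_2\ge0$, and we reuse them in \S\ref{sec:two}. Let $U=\sum_jw_j\tau_j$ be the weighted sum of the quotes.

\paragraph{Dual Variables.} Take $\kappa=K$, and define
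\[ \alpha_j=\frac{w_j\tau_j}{2},\qquad\beta_t=\sum_k\delta_k\cdot\one\big[r_k\le t\le C_k+\tau_k/K\big]. \]

\begin{lemma}[Dual Feasibility]\label{lem:dual}
These variables satisfy~\eqref{eq:dual}, and $U\le4K\cdot\OPT+8\eta\cdot\ALG$.
\end{lemma}
\begin{proof}
Fix a job $j$ and a plan $(F,y)$. Let $\sigma=\tau_j/2$, so that $\alpha_j=w_j\sigma$ and $j$ does not accept $\sigma$. If $F\ge\sigma/K$, then $\alpha_j\le Kw_jF$ and we are done.

Otherwise, let $\bar y=\frac1\sigma\int y(t)\,dt$. Since $F<\sigma/K\le\sigma$, this is the average of $y$ over $[r_j,r_j+\sigma]$, and it lies in $[0,1/K]^d$. By concavity, $u_j(\bar y)\ge p_j/\sigma$. As $\sigma$ is not accepted, we must have $\ip{\lambda^j(\sigma)}{\bar y}>w_j$. In other words,
\[ \alpha_j<\int\ip{\lambda^j(\sigma)}{y(t)}\,dt . \]
Every job $k$ that contributes to $\lambda^j(\sigma)$ has $r_k\le r_j<C_k$ and $\tau_k\ge\sigma$. It therefore contributes to $\beta_t$ for all $t\in[r_j,r_j+F]$. Thus $\lambda^j(\sigma)\le\beta_t$ on this interval, and~\eqref{eq:dual} follows.

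For the objective, \eqref{eq:norm} and $K\ge8\eta$ give
\[ \int\|\beta_t\|_1\,dt\ \le\ 2\eta\sum_kw_k\Big(F_k+\frac{\tau_k}{K}\Big)\ \le\ 2\eta\cdot\ALG+\frac U4 . \]
Since $\sum_j\alpha_j=U/2$, inequality~\eqref{eq:weak} yields $U/4\le K\cdot\OPT+2\eta\cdot\ALG$.
\end{proof}

Next we show that the jobs that overrun their quotes cost little.

\begin{lemma}[Meeting the Quotes]\label{lem:meet}
If $\eta\le8L$ and $s_1\ge1024L/\eta$, then $\sum_{j:\,F_j\ge2\tau_j}w_jF_j\le\ALG/4$.
\end{lemma}
\begin{proof}
Call an alive job ripe if $a_j(t)\ge\tau_j$. Every job with $F_j\ge2\tau_j$ is then settled. It suffices to verify the hypothesis of Lemma~\ref{lem:fair} with $H=8L/\eta\ge1$.

Fix $t$. For $m\ge0$, let $S_m$ be the set of alive jobs with $2^m\tau_j\le a_j(t)<2^{m+1}\tau_j$. These sets partition the ripe jobs. Suppose $k<j$ both lie in $S_m$. Then
\[ 2^{m+1}\tau_k\ >\ a_k(t)\ \ge\ a_j(t)\ \ge\ 2^m\tau_j , \]
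and so $\tau_k\ge\tau_j$, because quotes are powers of two. Also $C_k>t\ge r_j$. Hence $\delta_k$ is a summand of $\lambda^j(\tau_j)$, and~\eqref{eq:split} implies~\eqref{eq:growth} for $S_m$. The bundles lie in $[0,1/\eta]^d$ because $K\ge\eta$. So Lemma~\ref{lem:load} gives a set $S'_m\subseteq S_m$ whose bundles sum to at most $(H/2)\cdot\one$.

Give each $j\in S'_m$ the bundle $2^{-m}y_j/H$. Each resource then has load at most $\sum_m2^{-m}/2=1$. Job $j$ gets rate at least $2^{-m}p_j/(H\tau_j)\ge p_j/(Ha_j(t))$. The ripe jobs left out have weight at most $\sum_mw(S_m)/32\le w(A^t)/32$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pf}]
Take $\eta=1/64$, so that $K=1$ and $1024L/\eta=2^{16}L$. By Lemmas~\ref{lem:meet} and~\ref{lem:dual},
\[ \ALG\ \le\ \tfrac14\ALG+2U\ \le\ \tfrac14\ALG+8\,\OPT+\tfrac14\ALG.\qedhere \]
\end{proof}

\section{Analysis II: The Tight Guarantee for Known Sizes}\label{sec:two}

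We now turn on the greedy rule, with the values $\theta_j=w_j\tau_j/p_j$ from \S\ref{sec:quotes}. Set
\[ \eta=4\sqrt L,\qquad K=8\eta,\qquad s_1=\frac{1024L}{\eta},\qquad s_2=64\eta . \]
The total speed is $512\sqrt L$, and Lemma~\ref{lem:meet} applies.

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
The greedy rule processes at most $p_j$ units of job $j$, so $V\le U$. The optimum processes exactly $p_j$ units. Hence Lemmas~\ref{lem:greedy} and~\ref{lem:dual} give
\begin{equation}\label{eq:late}
\sum_{j:\,F_j\ge F^*_j}w_j\tau_j\ \le\ \frac{U}{s_2}\ \le\ \frac{32\eta\cdot\OPT+8\eta\cdot\ALG}{64\eta}\ =\ \frac{\OPT}{2}+\frac{\ALG}{8}.
\end{equation}
Every job falls into at least one of three classes.
\begin{itemize}
\item Jobs with $F_j<F^*_j$ contribute at most $\OPT$.
\item Jobs with $F_j\ge2\tau_j$ contribute at most $\ALG/4$, by Lemma~\ref{lem:meet}.
\item Jobs with $F^*_j\le F_j<2\tau_j$ contribute at most $\OPT+\ALG/4$, by~\eqref{eq:late}.
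\end{itemize}
Thus $\ALG\le2\,\OPT+\ALG/2$, and the algorithm is $4$-competitive.
\end{proof}

\section{Analysis III: Speed $O(\sqrt{\log d})$ for Unknown Sizes}\label{sec:three}

Without the size of a job we cannot compute its quote. Instead, a job prepares one split for every time scale, and a split starts to count once the job is old enough. This parallels the epochs of~\cite{GKS21}, each of which has its own division of the weight. Only a constant number of a job's splits count at any one time.

In this section all jobs have fixed demands. Every plan for job $j$ then satisfies
\begin{equation}\label{eq:volume}
\int y(t)\,dt\ \ge\ p_jb_j .
\end{equation}
We use the parameters
\[ \eta=4\sqrt L,\qquad q=2\sqrt\eta,\qquad s_1=\frac{1024L}{\eta},\qquad s_2=256\eta,\qquad B=q\,s_2 . \]
The total speed is $1280\sqrt L$. Note that $q\ge2$ and $q^2=4\eta$.

\subsection{Defining the Splits and Values}

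A \emph{scale} is an integer power of $q$. Each job $k$ has a split $\delta^\sigma_k$ for every scale $\sigma$. This split is \emph{visible} at time $t$ if $k\in A^t$ and $\sigma/q^2\le a_k(t)<q\sigma$.

When job $j$ arrives, we define the following for every scale $\tau$. Let $\lambda^j(\tau)$ be the sum of the splits $\delta_k^\sigma$ that are visible at time $r_j$ and have $\sigma\ge\tau$. This is a finite sum over strictly earlier jobs. Let $\pi_j(\tau)=\ip{\lambda^j(\tau)}{b_j}$ be the price of one unit of processing, and set
\[ \delta^\tau_{ij}\ =\ \eta\,w_j\Big(\frac{\lambda^j_i(\tau)\,b_{ij}}{\pi_j(\tau)}+\frac1d\Big), \]
where $0/0$ is read as $0$. Each split satisfies~\eqref{eq:norm}. The price $\pi_j(\tau)$ is non-increasing in $\tau$ and takes finitely many values.

The greedy rule uses the values
\[ \theta_j(t)\ =\ \max\big\{\pi_j(\tau)\ :\ \tau\text{ is a scale with }Bw_j\tau>V_j(t)\big\}. \]
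These change finitely often, and computing them does not require $p_j$. For every scale $\tau$,
\begin{equation}\label{eq:value}
\theta_j(t)\ge\pi_j(\tau)\ \text{ while }V_j(t)<Bw_j\tau,\qquad\theta_j(t)\le\pi_j(\tau)\ \text{ afterwards.}
\end{equation}

\subsection{Setting the Duals}

Take $\kappa=Bq^3$, and define
\[ \alpha_j=V_j,\qquad\beta_t=\sum_{k,\sigma}\delta^\sigma_k\cdot\one\big[\sigma/q^2\le t-r_k<2\min\{F_k,q\sigma\}\big]. \]

\begin{lemma}[Dual Feasibility]\label{lem:ncdual}
These variables satisfy~\eqref{eq:dual}, and $V\le Bq^3\cdot\OPT+16\eta\cdot\ALG$.
\end{lemma}
\begin{proof}
Fix a job $j$ and a plan $(F,y)$. Let $\tau$ be the smallest scale that is at least $q^2F$, so $\tau<q^3F$. By~\eqref{eq:value} and~\eqref{eq:volume},
\[ V_j\ \le\ Bw_j\tau+p_j\pi_j(\tau)\ \le\ Bq^3w_jF+\int\ip{\lambda^j(\tau)}{y(t)}\,dt . \]
Suppose $\delta^\sigma_k$ is a summand of $\lambda^j(\tau)$, and let $a=r_j-r_k$. Then $F\le\tau/q^2\le\sigma/q^2\le a<\min\{F_k,q\sigma\}$. For $t\in[r_j,r_j+F]$ we have $a\le t-r_k\le2a$, so $\delta^\sigma_k$ is also a summand of $\beta_t$. This proves~\eqref{eq:dual}.

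Job $k$ contributes to $\beta_t$ only if $0<t-r_k<2F_k$. It then contributes only scales $\sigma$ with $(t-r_k)/(2q)<\sigma\le q^2(t-r_k)$. There are at most four of these, because $2q^3\le q^4$. By~\eqref{eq:norm}, $\int\|\beta_t\|_1\,dt\le\sum_k2F_k\cdot4\cdot2\eta w_k=16\eta\cdot\ALG$. The bound on $V$ now follows from~\eqref{eq:weak}.
\end{proof}

\subsection{Comparing the Objectives}

For an alive job of positive age, let $\sigma_j(t)$ be the largest scale that is at most $a_j(t)$. Call $j$ \emph{ripe} at time $t$ if
\begin{equation}\label{eq:ripe}
a_j(t)\ge q^2F^*_j\qquad\text{and}\qquad p_j\,\pi_j(\sigma_j(t))\le w_j\,a_j(t).
\end{equation}

\begin{lemma}\label{lem:ncmeet}
The settled jobs contribute at most $\ALG/4$ to the objective.
\end{lemma}
\begin{proof}
Fix $t$ and drop it from the notation. Let $S$ be the set of ripe jobs. For $j\in S$, put $y_j=p_jb_j/a_j$ and $\delta_j=\delta_j^{\sigma_j}$. The optimum finishes $j$ within time $F^*_j$, so $p_jb_{ij}\le F_j^*$ and $p_j/c_j\le F^*_j$. By the first condition in~\eqref{eq:ripe}, $y_j\in[0,1/q^2]^d\subseteq[0,1/\eta]^d$ and $u_j(y_j)=p_j/a_j$. The second condition gives
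\begin{equation}\label{eq:ncgrowth}
\delta_{ij}\ \ge\ \eta\,y_{ij}\,\lambda^j_i(\sigma_j).
\end{equation}

We now check~\eqref{eq:growth}. Let $k<j$ be in $S$. Then $\sigma_k\ge\sigma_j$, and at time $r_j$ job $k$ was alive with age less than $q\sigma_k$. So $\delta_k$ is a summand of $\lambda^j(\sigma_j)$ unless $r_j-r_k<\sigma_k/q^2\le a_k/q^2$.

Suppose this exception occurs, and consider any $l\in S$ with $k\le l\le j$. It has age $a_l\ge a_k-a_k/q^2\ge a_k/2$. Also $F^*_l\le a_l/q^2\le a_k/q^2$, so the optimum processes $l$ entirely within $[r_k,\,r_k+2a_k/q^2]$. Summing over these jobs $l$ and using~\eqref{eq:volume}, we get for every resource $i$
\[ \sum_l y_{il}\ \le\ \frac{2}{a_k}\sum_lp_lb_{il}\ \le\ \frac{2}{a_k}\cdot\frac{2a_k}{q^2}\ =\ \frac1\eta . \]
So such a job $k$ does not appear in the sum in~\eqref{eq:growth}. Hence~\eqref{eq:ncgrowth} implies~\eqref{eq:growth}.

Let $S'$ be the set given by Lemma~\ref{lem:load}, and put $H=8L/\eta\ge1$. The bundles $y_j/H$ for $j\in S'$ are feasible, and they give rates at least $p_j/(Ha_j)$. Since $s_1=128H$, Lemma~\ref{lem:fair} applies.
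\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nc}]
The settled jobs contribute at most $\ALG/4$, and the jobs with $F_j\le2q^2F^*_j$ contribute at most $2q^2\,\OPT$. Consider any other job $j$. It fails to be ripe at some age $a\ge F_j/2>q^2F^*_j$, so it violates the second condition in~\eqref{eq:ripe}. Let $\tau$ be the largest scale that is at most $a$. Then
\[ p_j\pi_j(\tau)>\frac{w_jF_j}{2}\qquad\text{and}\qquad\tau>\frac{F_j}{2q}. \]
Two cases arise.
\begin{itemize}
\item If $V_j\ge Bw_j\tau$, then $w_jF_j\le2qV_j/B=2V_j/s_2$. These jobs contribute at most $2V/s_2$.
\item Otherwise $\theta_j(t)\ge\pi_j(\tau)$ throughout the life of $j$, by~\eqref{eq:value}. As $F_j\ge F^*_j$, we get $\int\theta_j(t)x^*_j(t)\,dt\ge p_j\pi_j(\tau)>w_jF_j/2$. By Lemma~\ref{lem:greedy}, these jobs also contribute at most $2V/s_2$.
\end{itemize}
By Lemma~\ref{lem:ncdual}, $4V/s_2\le4q^4\,\OPT+\ALG/4$. Altogether, $\ALG\le(2q^2+4q^4)\,\OPT+\ALG/2$. Since $q^4=256L$, the competitive ratio is $O(\log d)$.
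\end{proof}

\section{Discussion}
We have determined, up to a constant factor, the speed that clairvoyant algorithms need. Three questions remain. (i)~How much speed does a \emph{non-clairvoyant} algorithm need for a \emph{constant} ratio? Our results place it between $\Omega(\sqrt{\log d})$ and $O(\log d)$. (ii)~Does Theorem~\ref{thm:nc} extend to all concave rate functions? Its proof uses the fact that a job cannot choose which resources to consume. (iii)~For fixed $d$ and speed $1+\varepsilon$, is the competitive ratio bounded by any function of $d$ and $\varepsilon$? By Theorem~\ref{thm:lb}, such a function would have to be at least $2^{d^{1/4}}$ for large $d$.

\appendix
\section{Missing Proof of Section~\ref{sec:hard}}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:labels}]
Choose all labels independently. Each is light with probability $1/2$, and is a uniform vector in $\{0,1\}^M$ otherwise. Fix $Q_1,\dots,Q_D$ and $m_1,\dots,m_D$, and fix a pair $(Q,h)$ that is not excluded by the statement. At least one such pair exists, because $R\ge2$.

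A resource passes each $(Q_\ell,m_\ell)$ independently with probability at least $1/4$. So
\[ \mu:=\E|I|\ \ge\ 4^{-D}d\ \ge\ 1024\,D\ln(RM). \]
Condition on a resource being in $I$. It is hit by $(Q,h)$ with probability $1/4$ if $Q$ is not one of the $Q_\ell$. If $Q=Q_\ell$ and $m_\ell\notin\{0,h\}$, this probability is $1/2$. Hence the number $N$ of resources in $I$ that are hit has expectation at least $\mu/4$.

Different resources are independent, so Chernoff bounds give
\[ \Pr\big[\,|I|>3\mu/2\,\big]\le e^{-\mu/12}\qquad\text{and}\qquad\Pr\big[\,N<3\mu/16\,\big]\le e^{-\mu/128}. \]
The two probabilities sum to at most $2(RM)^{-8D}$. If neither event occurs, then $N>0$ and $N\ge|I|/8$.

The round $Q_D$ determines $Q_1,\dots,Q_{D-1}$. So the number of choices for the rounds $Q_\ell$, the types $m_\ell$ and the pair $(Q,h)$ is at most $(RM)^D(M+1)^D(RM)^DM\le(RM)^{4D}$. By a union bound, some labelling works for all of them.
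\end{proof}

\end{document}
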